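\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Decay up to the critical mass for the parabolic-parabolic Keller-Segel model in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every solution of the parabolic-parabolic Keller-Segel system in the plane with mass $M\le8\pi$ is global and that its cell density tends to zero uniformly. No symmetry, entropy or moment assumption is made. The density decays like $1/t$, unless $M=8\pi$, the chemical is not degraded and its relaxation time $\e$ is at most $1/2$. In that case it decays at least like $t^{-2\e+o(1)}$. Both the threshold $1/2$ and the exponent $2\e$ are sharp.
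\end{abstract}

\paragraph{keywords.} Chemotaxis, parabolic system, critical mass, decay rates, energy method, Onofri inequality, Gagliardo-Nirenberg-Sobolev inequality.

\section{Introduction}

Many cells climb the gradient of a chemical that they secrete themselves. This feedback drives, for instance, the aggregation of starving amoebae, and it competes with the random motion of the cells. The simplest description of the competition is the Patlak-Keller-Segel model \cite{KS,Pa}, which reads in dimensionless form
\begin{equation}\label{KS}
\left\{\begin{aligned}
\partial_tn&=\Delta n-\nabla\cdot(n\nabla c),&&t>0,\ x\in\R^2,\\
\e\partial_tc&=\Delta c+n-\alpha c,&&t>0,\ x\in\R^2,
\end{aligned}\right.\qquad (n,c)(\cdot,0)=(n_0,c_0).
\end{equation}
Here $n$ is the cell density, $c$ is the concentration of the chemical, $\e$ is its relaxation time and $\alpha\ge0$ is its degradation rate. The mass $M=\int n_0$ is conserved.

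When $\e=\alpha=0$, solutions are global exactly when $M\le8\pi$ \cite{BDP,Wei}. For $M=8\pi$, those with finite second moment blow up in infinite time \cite{BCM}, at a universal rate \cite{BC}.

For $\e>0$, Calvez and Corrias \cite{CC} proved global existence when $M<8\pi$, for data with finite entropy and logarithmic moment. Mizoguchi \cite{Mi13} removed these two assumptions, and treated $M=8\pi$ under a symmetry or moment condition. Hosono \cite{Ho1} obtained global existence for general data of mass $8\pi$, with $\e=1$. Above $8\pi$, finite time blow-up occurs \cite{Mi20}.

The bounds behind these existence results deteriorate with time, because the free energy of a spreading solution tends to $-\infty$. Uniform bounds are known for data that are small in a sense depending on $\e$ \cite{NSU,CEM}, and for $M<4\pi$ \cite{NSY}. Recently Hosono \cite{Ho2} proved boundedness for radial solutions with $M<8\pi$ and $\alpha>0$. To our knowledge, boundedness was open for general data with $4\pi\le M<8\pi$, and for $M=8\pi$ even in the radial case.

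Our aim is to prove boundedness and decay in the whole range $M\le8\pi$. We write $G_t$ for the heat kernel.

\begin{thm}[Global existence and decay]\label{th:main}
Assume $\e>0$ and $\alpha\ge0$. Let $n_0,c_0$ be non-negative and such that
\begin{description}
\item[(H1)] $n_0\in L^1(\R^2)$ and $0<M\le8\pi$;
\item[(H2)] $c_0\in H^1(\R^2)$, and also $c_0\in L^1(\R^2)$ if $\alpha=0$.
\end{description}
Then the solution of \eqref{KS} is global, and the following estimates hold for $t\ge1$.
\begin{enumerate}[(i)]
\item If $M<8\pi$, or $\alpha>0$, or $\e>\frac12$, then $C^{-1}t^{-1}\le\|n(t)\|_\infty\le Ct^{-1}$.
\item If $M=8\pi$, $\alpha=0$ and $\e\le\frac12$, then $\|n(t)\|_\infty\le C_\delta\,t^{-2\e+\delta}$ for every $\delta>0$.
\end{enumerate}
Moreover, if $\alpha>0$ then $\|n(t)-MG_t\|_1\to0$ as $t\to\infty$.
\end{thm}

By Nash's inequality, (H2) is the hypothesis made on $c_0$ in \cite{CC}. The theorem shows in particular that any $\e>0$ suppresses the infinite time blow-up at the critical mass. The exceptional case (ii) is genuine.

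\begin{thm}[Concentration at the diffusive scale]\label{th:sharp}
In case (ii), assume that $\int|x|^2n_0<\infty$. Then $t\,n(\sqrt t\,\cdot,t)\rightharpoonup8\pi\delta_0$, and hence $t\|n(t)\|_\infty\to\infty$. If in addition the data are radial, then $\|n(t)\|_\infty=t^{-2\e+o(1)}$.
\end{thm}

The value $\e=\frac12$ already appears in the study of self-similar solutions \cite{BCD,CEM}. We do not determine the factor $t^{o(1)}$, and we prove the matching lower bound only for radial data. Nor do we identify the asymptotic profile when $\alpha=0$; on this question see \cite{CEM}, where the optimal decay rate is a hypothesis.

The proofs use two functionals. The first is a free energy with truncated entropy. Modified entropies of this kind are due to Nagai \cite{Na}, and were used at the critical mass in \cite{Ho1}. As in the radial argument of \cite{Ho2}, we bound the energy at the times when its dissipation is bounded. The second functional is a truncation of $\int\sqrt n$. Blanchet, Carlen and Carrillo \cite{BCC} discovered that, for $\e=\alpha=0$, the production of $\int\sqrt n$ is the deficit in a sharp Gagliardo-Nirenberg-Sobolev inequality. For \eqref{KS} there is an extra term $\frac12\int(\e\partial_tc+\alpha c)\sqrt n$. If $\alpha=0$ and the whole mass $8\pi$ sits near one point, then $\e\partial_tc\simeq2\e/t$ there. So the width of the aggregate should grow like $t^\e$, to be compared with $\sqrt t$.

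Sections \ref{s:energy} and \ref{s:gns} introduce the two functionals, and Section \ref{s:reg} turns them into pointwise bounds. Section \ref{s:global} proves global existence and treats $M<8\pi$. The critical mass is studied in Section \ref{s:pos} for $\alpha>0$ and in Section \ref{s:zero} for $\alpha=0$. Theorem \ref{th:sharp} is proved in Section \ref{s:sharp}. The appendix contains the proof of a stability estimate.

Integrals without a domain are over $\R^2$, and $A\lesssim B$ means $A\le CB$. We write $u_\pm$ for the positive and negative parts of $u$. Hypotheses (H1)-(H2) are in force throughout.

\section{The truncated free energy and the area control}\label{s:energy}

We use the standard local theory; see \cite[Proposition 3.1]{Ho1}, whose proof does not depend on the value of $\e$. There is a unique maximal mild solution on an interval $[0,T^*)$. It has mass $M$, and $t\|n(t)\|_\infty$ is bounded near $t=0$. For $t>0$ it is positive and $C^1$ in time with values in $(L^1\cap H^k)\times H^k$ for every $k$. If $T^*<\infty$, then $n$ is unbounded near $T^*$. From
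\begin{equation}\label{duh}
c(t)=e^{-\alpha t/\e}G_{t/\e}*c_0+\frac1\e\int_0^te^{-\alpha s/\e}G_{s/\e}*n(t-s)\,ds
\end{equation}
we get $\|c(t)\|_2^2\lesssim1+t$, and $\|c(t)\|_2\lesssim1$ if $\alpha>0$.

The solution \emph{rescaled at time $T$},
\[
n^T(x,t)=Tn(\sqrt Tx,Tt),\qquad c^T(x,t)=c(\sqrt Tx,Tt),
\]
solves \eqref{KS} with $\alpha T$ in place of $\alpha$. We often drop the superscript. The constants in the estimates of Sections \ref{s:energy}--\ref{s:reg} depend only on $\e$, $M$, $\|\nabla c_0\|_2$ and the stated parameters, so they do not depend on $T$.

Set $j=\nabla n-n\nabla c$ and $a=\e\partial_tc+\alpha c=\Delta c+n$. For $\ka>0$ define
\begin{gather*}
\cH_\ka=\int n\log\Big(1+\frac n{\ka^2}\Big),\qquad
\cE_\ka=\cH_\ka-\int nc+\frac12\|\nabla c\|_2^2+\frac\alpha2\|c\|_2^2,\\
D_\ka=\int\frac{|j|^2}{n+\ka^2}+\|a_-\|_2^2\ \le\ \cD_\ka=\int\frac{|j|^2}{n+\ka^2}+\|\e\partial_tc\|_2^2 .
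\end{gather*}
The quantities $\cE_\ka$ and $\int\cD_\ka\,dt$ are invariant under rescaling if $\ka$ is replaced by $\ka\sqrt T$. Since $\partial_tn=\nabla\cdot j$,
\begin{equation}\label{flux}
\Big|\frac d{dt}\int n\phi\Big|^2\le D_\ka\int(n+\ka^2)|\nabla\phi|^2 .
\end{equation}
If $\psi(0)=0$ and $\psi'(s)/s$ is locally bounded, an integration by parts gives
\begin{equation}\label{id}
\int\frac{\psi'(n)}n\nabla n\cdot j=\int\frac{\psi'(n)}n|\nabla n|^2-\int\psi(n)(n-a).
\end{equation}
When $\psi=F-sF'$, the left hand side is $\frac d{dt}\int F(n)$.

\begin{proposition}\label{p:energy}
For every $\ka>0$,
\begin{gather}
\cE_\ka'\le-\int\frac{|j|^2}{n+\ka^2}-\e\|\partial_tc\|_2^2+M\ka^2+\sqrt M\ka\|a_-\|_2\le-C^{-1}\cD_\ka+C\ka^2,\label{dE}\\
\cE_\ka\ge-C-M\log(1+\ka^2\|c\|_2^2).\label{lowE}
\end{gather}
\end{proposition}
\begin{proof}
By scaling, take $\ka=1$. The function $h(s)=s\log(1+s)$ satisfies $sh''=1-(1+s)^{-2}$ and $h''\ge(1+s)^{-1}$. Hence
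\[
\cE_1'+\e\|\partial_tc\|_2^2=-\int j\cdot(h''(n)\nabla n-\nabla c)=-\int h''(n)|j|^2+\int\frac{j\cdot\nabla c}{(1+n)^2}.
\]
The last integral is at most $\int\nabla\frac n{1+n}\cdot\nabla c=\int\frac n{1+n}(n-a)$. This gives \eqref{dE}.

Let $\Omega=\{c>1\}$, so that $|\Omega|\le\|c\|_2^2$, and let $M'=\int_\Omega n$. Jensen's inequality gives
\[
\cH_1-\int nc\ge M'\log M'-M'\log\int_\Omega e^{c-1}-M.
\]
The Moser-Trudinger inequality \cite{Mo} gives $\int_\Omega e^{c-1}\lesssim|\Omega|\exp(\|\nabla c\|_2^2/16\pi)$. Since $M'\le8\pi$, \eqref{lowE} follows.
\end{proof}

The next lemma says that the region occupied by the cells cannot shrink too fast.

\begin{lem}[Area Lemma]\label{l:area}
For $k>0$, the quantity $A_k=\int\frac n{n+k}$ satisfies $\frac d{dt}\sqrt{1+A_k}\ge-\frac12(M+\|a_-\|_2)$.
\end{lem}
\begin{proof}
Apply \eqref{id} with $\psi=s^2/(s+k)^2$. It gives $A_k'\ge-M-\sqrt{A_k}\,\|a_-\|_2$.
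\end{proof}

\section{\emph{A priori} estimates from the Gagliardo-Nirenberg-Sobolev inequality}\label{s:gns}

We call \emph{bubbles} the functions
\[
U_{\la,\xi}(x)=\frac{8\la^2}{(\la^2+|x-\xi|^2)^2},\qquad U_\la=U_{\la,0}.
\]
They have mass $8\pi$, and $\int U_\la^{3/2}=8\sqrt2\pi/\la$. The following is a variant of the stability estimate of Carlen and Figalli \cite{CF}. It is proved in the appendix.

\begin{lem}\label{l:gns}
Let $f\in H^1(\R^2)$ be non-negative with $0<\int f^4\le8\pi$. Set $\Gamma=8\int|\nabla f|^2-\int f^6$ and $\la=8\sqrt2\pi/\int f^6$. Then $\Gamma\ge0$, and for some $\xi\in\R^2$
\[
8\pi-\int f^4+\big\|f^2-U_{\la,\xi}^{1/2}\big\|_2^2\lesssim\la\Gamma,\qquad
\big\|f^{3/2}-U_{\la,\xi}^{3/8}\big\|_4^4\lesssim\la\Gamma^2 .
\]
\end{lem}

Let $\Phi(s)=\frac92s-2s^2$ for $s\le1$ and $\Phi(s)=\sqrt s+\frac32$ for $s\ge1$. This function is concave, and $\min(s,\sqrt s)\le\Phi\le\frac92\min(s,\sqrt s)$. The function $\varphi=2(\Phi-s\Phi')$ equals $4s^2$ for $s\le1$ and $\sqrt s+3$ for $s\ge1$. Define
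\[
S_\ka=\int\ka\,\Phi(n/\ka^2),\qquad\varphi_\ka(s)=\ka\,\varphi(s/\ka^2),\qquad f_\ka=\min(n^{1/4},\ka^{-3/2}n),
\]
and let $\Gamma_\ka$ be the deficit $\Gamma$ of $f_\ka$. We have $\varphi_\ka(n)\le4\sqrt n$. Moreover, using Jensen's inequality for the second bound,
\begin{equation}\label{jensen}
\int f_\ka^6\ge\int n^{3/2}-M\ka,\qquad
\cH_\ka\le2M\log\Big(1+\frac1\ka\int_{\{n>\ka^2\}}n^{3/2}\Big)+C .
\end{equation}

\begin{lem}\label{l:S}
For every $\ka>0$,
\begin{gather}
2S_\ka'\ge\Gamma_\ka-4M\ka+\int a\,\varphi_\ka(n),\label{S1}\\
|S_\ka'|\lesssim\sqrt{D_\ka(1+\cH_\ka)}+D_\ka/\ka.\label{S2}
\end{gather}
\end{lem}
\begin{proof}
Take $\ka=1$. We have $\frac{\varphi'(n)}n|\nabla n|^2=8|\nabla f_1|^2$ and $n\varphi(n)\le f_1^6+4n$. So \eqref{id} gives \eqref{S1}.

Let $N=\int|\nabla n|^2/(1+n)^2$. Since $\varphi'(s)/s\lesssim(1+s)^{-3/2}$, we have $|S_1'|\lesssim\sqrt{D_1N}$. Now use \eqref{id} with $\psi'=s/(1+s)^2$, for which $\psi\le\log(1+s)\le\sqrt s$. We obtain $N\le\sqrt{D_1N}+\cH_1+\sqrt{MD_1}$. Thus $N\lesssim1+\cH_1+D_1$.
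\end{proof}

\begin{lem}[Bubble Lemma]\label{l:bubble}
Fix $\ka>0$ and a time. Let $\la,\xi$ be associated with $f_\ka$ by Lemma \ref{l:gns}, and let $g=\sqrt n-\sqrt{U_{\la,\xi}}$. Then
\begin{equation}\label{bub}
8\pi-M+\|g\|_2^2\lesssim\la\Gamma_\ka,\qquad\int_{\{n>16U_{\la,\xi}\}}n^{3/2}\lesssim\la\Gamma_\ka(\Gamma_\ka+\ka).
\end{equation}
If $D_\ka\le\ka^2$, then
\begin{equation}\label{static}
\Gamma_\ka+\int a_+\varphi_\ka(n)\lesssim\ka\sqrt{1+\cH_\ka}\lesssim\ka\sqrt{\log(2+1/(\ka\la))}.
\end{equation}
\end{lem}
\begin{proof}
Since $f_\ka^2\le\sqrt n$, we have $\|\sqrt n-f_\ka^2\|_2^2\le M-\int f_\ka^4$. This gives the first bound in \eqref{bub}. For the second, use the $L^4$ estimate of Lemma \ref{l:gns} where $n\ge\ka^2$, and $n^{3/2}\le\ka n\lesssim\ka g^2$ on the rest of the set. Finally, \eqref{static} follows from \eqref{jensen} and Lemma \ref{l:S}.
\end{proof}

\section{Regularizing effect}\label{s:reg}

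When $\nabla c$ is bounded, the equation for $n$ satisfies the local maximum principle $n(x,t)\lesssim\iint_{Q_1(x,t)}n$ and the parabolic Harnack inequality \cite{AS}. Here $Q_r(x,t)=B_r(x)\times[t-r^2,t]$. We begin with a small mass criterion of a familiar type, proved by a doubling argument as in \cite{PQS}.

\begin{lem}\label{l:reg}
There is $m_*>0$ such that the following holds for $t\ge2r^2$.
\begin{enumerate}[(i)]
\item If $n\le N/r^2$ in $Q_r(x,t)$, then $|\nabla c(x,t)|\lesssim(1+N)/r$.
\item If $\int_{B_r(x)}n(s)\le m_*$ for all $s\in[t-r^2,t]$, then $n(x,t)\le16/r^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $r=1$. For (i), use \eqref{duh} and $|\nabla G_{s/\e}(z)|\lesssim(|z|+\sqrt s)^{-3}$. The cylinder contributes at most $CN$, its complement at most $CM$, and the initial datum at most $C\|\nabla c_0\|_2$.

For (ii), let $(y,s)$ maximize $d^2n$ on $Q_1(x,t)$, where $d(y,s)=\min(1-|y-x|,\sqrt{s-t+1})$. Suppose that the maximum exceeds $16$, and put $\rho=n(y,s)^{-1/2}$. On $Q_{2\rho}(y,s)$ we have $d\ge d(y,s)/2$, hence $n\le4/\rho^2$. By (i), $|\nabla c|\lesssim1/\rho$ on $Q_\rho(y,s)$. The local maximum principle gives $\rho^{-2}\lesssim m_*\rho^{-2}$, which is false for small $m_*$.
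\end{proof}

The next result converts a lower bound on $S_\ka$ into an almost sharp upper bound on $n$.

\begin{thm}\label{th:reg}
Let $K\ge1$, $0<\ka\le1$ and $L=1+\log(1/\ka)$. Suppose that a rescaled solution satisfies
\[
8\pi-M+\ka S_\ka\ge\ka^2/K\qquad\text{on }[t_1,t_2]\subset[\tfrac12,1].
\]
Then, with constants depending on $K$:
\begin{enumerate}[(i)]
\item $\cH_\ka\lesssim L+D_\ka/\ka^2$ on $[t_1,t_2]$;
\item if $t_2-t_1\ge1/(KL)$ and $\int_{t_1}^{t_2}D_\ka\le K\ka^2$, then $\|n(t_2)\|_\infty\le\ka^{-2}e^{C\sqrt L}$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $D=D_\ka$. Let $\nu=AL/\ka$, with $A$ large, and $\Lambda=\int_{\{n>\nu^2\}}n^{3/2}$. By \eqref{jensen}, $\cH_\nu\lesssim1+\Lambda/\nu$. Also $\cH_\ka\le\cH_\nu+CL\log A$.

{\sl First step: concentration requires dissipation.} We show that, for a suitable $A=A(K)$,
\begin{equation}\label{cost}
\Lambda\ge\nu\quad\Longrightarrow\quad D>2K^2L\ka^2\quad\text{and}\quad\Lambda\lesssim\ka^{-2}\sqrt{D(L+\cH_\nu)}.
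\end{equation}
Assume $\Lambda\ge\nu$ and let $\ka'=\max(\ka,\sqrt D)$. We claim that, with a constant independent of $A$,
\begin{equation}\label{cost2}
\Lambda\lesssim\ka^{-2}\ka'\sqrt{L\log A+\cH_\nu}.
\end{equation}
This is clear if $\Lambda\le2M\ka'$. Otherwise apply Lemma \ref{l:bubble} with $\ka'$. By \eqref{jensen}, $\la\lesssim1/\Lambda\le1/\nu$. Hence
\[
S_\ka\lesssim\int\min\Big(\sqrt{U_\la},\frac{U_\la}\ka\Big)+\frac{\|g\|_2^2}\ka
\lesssim\la\log\Big(2+\frac1{\ka\la}\Big)+\frac{\|g\|_2^2}\ka
\lesssim\ka\frac{\log A}A+\frac{\|g\|_2^2}\ka .
\]
For large $A$ the hypothesis gives $\ka^2\lesssim8\pi-M+\|g\|_2^2$. The right hand side is at most $C\la\ka'\sqrt{1+\cH_\ka}$, by \eqref{bub} and \eqref{static}. This proves \eqref{cost2}. Inserting $\cH_\nu\lesssim\Lambda/\nu$ in \eqref{cost2}, we find $\ka'^2\gtrsim\ka^2LA^2/\log A$. So \eqref{cost} holds for large $A$, which we now fix.

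Combining \eqref{cost} with $\cH_\nu\lesssim1+\Lambda/\nu$ gives $\cH_\nu\lesssim1+D/\ka^2$. This proves (i).

{\sl Second step: the differential inequality.} Assume $\Lambda\ge\nu$ and let $F=\int|\nabla n|^2/(n+\nu^2)$. Identity \eqref{id} with $\psi'=s/(s+\nu^2)$ gives $F\lesssim D+\int n^2$. The inequality $\int u^4\lesssim\|\nabla u\|_2\int u^3$ for $u=(\sqrt n-\nu)_+$ gives $\int n^2\lesssim\nu^2+\Lambda\sqrt F$. Hence $F\lesssim D+\Lambda^2$, and by \eqref{cost}
\[
\cH_\nu'\le2\sqrt{DF}\lesssim\ka^{-2}D\sqrt{L+\cH_\nu}.
\]
This inequality holds whenever $\cH_\nu$ exceeds a certain constant $C_1$, since $\Lambda<\nu$ implies $\cH_\nu\le C_1$.

{\sl Third step: conclusion.} The first half of $[t_1,t_2]$ contains a time with $D\le2K^2L\ka^2$. At that time $\cH_\nu\le C_1$ by \eqref{cost}. On the second half we therefore have $\sqrt{L+\cH_\nu}\le\sqrt{L+C_1}+C$, that is, $\cH_\nu\lesssim\sqrt L$. For $N>1$,
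\[
\int_{B_r(x)}n\le\pi r^2N\nu^2+\cH_\nu/\log N.
\]
Choose $N=e^{C\sqrt L}$ so that the last term is at most $m_*/2$, and $r^2=m_*/(2\pi N\nu^2)$. Lemma \ref{l:reg} gives (ii).
\end{proof}

\section{Global existence and subcritical decay}\label{s:global}

Suppose that $T^*<\infty$, and rescale so that $T^*=1$. By Proposition \ref{p:energy}, $\int_{1/2}^1\cD_1<\infty$. Since $n>0$, we have $A_k(\frac12)\to\infty$ as $k\to0$. By Lemma \ref{l:area} there is $k\in(0,1)$ with $A_k\ge1$ on $[\frac12,1)$. Thus $S_1\ge kA_k\ge k$ there. Theorem \ref{th:reg} with $\ka=1$ bounds $n$ on $[\frac34,1)$, a contradiction. So the solution is global.

\begin{proposition}\label{p:diss}
For $T\ge2$ we have $\int_1^T\cD_{1/\sqrt t}\,dt\lesssim\log T$. If $M<8\pi$ or $\alpha=0$, the solutions rescaled at times $T\ge1$ satisfy $\int_{1/2}^1\cD_1\,dt\lesssim1$.
\end{proposition}
\begin{proof}
Let $e(t)=\cE_{1/\sqrt t}(t)$ for $t\ge\frac12$. By Proposition \ref{p:energy}, $e$ is bounded below and
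\[
e'\le-C^{-1}\cD_{1/\sqrt t}+C/t .
\]
This gives the first assertion. For the second, it suffices to bound $e$ from above, and we may consider only times at which $e'\ge0$. Rescale such a time to $1$. Then $\|c\|_2\lesssim1$, and $\cD_1\le\ka^2$ for a constant $\ka\ge1$. Apply Lemma \ref{l:bubble} with this $\ka$. Testing the equation for $c$ against $c$ and using \eqref{jensen}, we get
\[
e\le\cH_1-\tfrac12\|\nabla c\|_2^2+C\le2M\log(1+1/\la)-\tfrac12\|\nabla c\|_2^2+C .
\]
We are done if $\la\gtrsim1$. By \eqref{bub} and \eqref{static}, this is the case when $M<8\pi$.

Now let $M=8\pi$, $\alpha=0$, and let $\la$ be small. Put $\ell=\log(1/\la)$ and $\psi=2\big(\log\frac1{\la^2+|x-\xi|^2}\big)_+$. Then $\|\psi\|_2\lesssim1$ and $\frac12\|\nabla\psi\|_2^2\le16\pi\ell+C$. Since $\|n-U_{\la,\xi}\|_1\lesssim\|g\|_2\lesssim\la^{1/3}$, we also have $\int n\psi\ge32\pi\ell-C$. Hence
\[
\tfrac12\|\nabla c\|_2^2\ge\int(n-a)\psi-\tfrac12\|\nabla\psi\|_2^2\ge16\pi\ell-C,
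\]
and $e\le C$.
\end{proof}

If $M<8\pi$, Proposition \ref{p:diss} and Theorem \ref{th:reg} with $\ka=1$ give $\|n(t)\|_\infty\lesssim1/t$.

Whenever this upper bound holds, the lower bound in Theorem \ref{th:main}(i) and the Gaussian asymptotics follow in a standard way (compare \cite{NSU,CEM}). Indeed, $\|\nabla c\|_\infty\lesssim t^{-1/2}$ by Lemma \ref{l:reg}. For a cut-off function $\chi$, we then have $\frac d{dt}\int n\chi(x/R)\ge-C(R^{-2}+R^{-1}t^{-1/2})$. So half of the mass stays in a ball of radius $C\sqrt t$, and $\|n\|_\infty\gtrsim1/t$. If $\alpha>0$, then \eqref{duh} gives $\|\nabla c\|_\infty\lesssim1/t$, and
\[
\|n(t)-G_{t-1}*n(1)\|_1\lesssim\int_1^t(t-s)^{-1/2}s^{-1}ds\to0 .
\]
It remains to prove the upper bounds for $M=8\pi$, which we assume from now on.

\section{The critical mass with degradation}\label{s:pos}

The first two lemmas of this section hold for all $\alpha\ge0$. Let $\bar c=0$ if $\alpha>0$. If $\alpha=0$, let $\bar c=\frac M\e\int_0^tG_{s/\e}\,ds$ be the signal emitted by a point mass, so that $\nabla\bar c=-4x|x|^{-2}e^{-\e|x|^2/4t}$.

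We say that $T$ is \emph{$\delta$-concentrated}, with centre $\xi_T$, if the following holds for $T/2\le t\le T$: in the region $|x-\xi_T|\ge\delta\sqrt T$, the mass of $n$ is at most $\delta$ and $|\nabla c-\nabla\bar c(\cdot-\xi_T)|\le\delta/\sqrt T$.

\begin{lem}\label{l:outer}
Let $T_m\to\infty$. Suppose that, after translations, $n^{T_m}(t)\rightharpoonup M\delta_0$ uniformly on $[\frac14,1]$ and, if $\alpha=0$, locally uniformly on $(0,1]$. Then, for each $\delta>0$, $T_m$ is $\delta$-concentrated for large $m$. Moreover $c^{T_m}(\cdot,1)\lesssim1$ outside $B_1$.
\end{lem}
\begin{proof}
By Lemma \ref{l:reg}, $n^{T_m}$ is bounded on $\{|x|\ge\delta/2\}\times[\frac13,1]$. Let $|x|\ge\delta$ and $t\ge\frac12$. In \eqref{duh}, the times $s\le s_0$ contribute $O(\sqrt{s_0})$ to $c$ and $\nabla c$. The rest of the integral converges uniformly, with its gradient, by dominated convergence. The initial term tends to zero because $\|c_0^T\|_2\to0$.
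\end{proof}

An aggregate cannot absorb the surrounding cells too quickly. To state this, set
\[
\cJ(t)=\inf_\xi\int n(x,t)\min(|x-\xi|^2/t,1)\,dx .
\]

\begin{lem}[Tail Lemma]\label{l:tail}
There are $\delta_1,R>0$ and $\beta\in(0,2)$, with $\beta=\frac12$ if $\alpha>0$, for which the following holds. If every time in $[T_0,T_1]$ is $\delta_1$-concentrated, then
\[
\cJ(t)\gtrsim m_0\,(t/T_0)^{-\beta}\quad\text{on }[T_0,T_1],\qquad m_0=\min_{|x-\xi_{T_0}|\le R\sqrt{T_0}}T_0\,n(x,T_0).
\]
\end{lem}
\begin{proof}
Let $\varpi(y)=e^{\bar c(y,1)-|y|^2/4}$ and $\mathcal A=\Delta+\nabla\log\varpi\cdot\nabla$. Let $\beta_1$ and $\phi_1>0$ be the first Dirichlet eigenvalue and eigenfunction of $-\mathcal A$ on the annulus $1/R<|y|<R$.

If $\alpha>0$, then $\beta_1\to0$ as $R\to\infty$, since points have zero capacity. If $\alpha=0$, then
\[
\mathcal A|y|^4=16|y|^2(1-e^{-\e|y|^2/4})-2|y|^4>-2|y|^4 .
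\]
So the Rayleigh quotient of $|y|^4$ in $L^2(\varpi)$ is less than $2$, and by truncation $\beta_1<2$ for large $R$. Fix $R$, $\beta$ and $p>1$ with $p\beta_1<\beta$.

Two balls that each carry more than half of the mass must meet. Hence, by interpolating the centres at dyadic times, we obtain a Lipschitz path $\xi(t)$ with $\xi(T_0)=\xi_{T_0}$, $|\xi(t)-\xi_t|\lesssim\delta_1\sqrt t$ and $\sqrt t|\xi'|\lesssim\delta_1$. Put $y=(x-\xi(t))/\sqrt t$ and $\phi=\phi_1^p$, extended by zero. Then
\[
t\frac d{dt}\int n\,\phi(y)\,dx=\int n\,(\mathcal A\phi+b\cdot\nabla\phi)(y)\,dx,\qquad b=\sqrt t(\nabla c-\xi')-\nabla\bar c(y,1),
\]
and $|b|\lesssim\delta_1$ on the annulus. Since $\mathcal A\phi=-p\beta_1\phi+p(p-1)\phi_1^{p-2}|\nabla\phi_1|^2$, Young's inequality gives $\mathcal A\phi+b\cdot\nabla\phi\ge-\beta\phi$ for small $\delta_1$. Thus $\int n\phi\gtrsim m_0(t/T_0)^{-\beta}$. Finally $\int n\phi\lesssim\cJ$, because half of the mass lies in $|y|\le1/(2R)$, away from the annulus.
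\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for $M=8\pi$, $\alpha>0$]
We work in the original variables.

{\sl First step: small densities decay.} Let $A$ be small and $\tau=8/A$. Suppose that $n\le A$ on $[t-2\tau,t]$. By \eqref{duh}, $\|\nabla c\|_\infty\lesssim A+e^{-\alpha\tau/\e}\lesssim A$ on $[t-\tau,t]$. Duhamel's formula for $n$ gives
\[
\|n(t)\|_\infty\le\frac M{4\pi\tau}+C\sqrt\tau A^2\le\frac A2 .
\]
By continuity, $n\le A/2$ at all later times. Iterating, we obtain $\|n(t)\|_\infty\lesssim1/t$.

{\sl Second step: a dichotomy.} For large $T$ let $\ka=T^{-0.4}$. By Proposition \ref{p:diss}, $\int_{T/2}^T\cD_\ka\lesssim\log T$. So there is $t_T\in[T/2,3T/4]$ with $\cD_\ka(t_T)\le\ka^2$. Apply Lemma \ref{l:bubble} at that time.

Suppose that $\la\ge T^{0.3}$ for arbitrarily large $T$. Then $\int n^{3/2}\lesssim T^{-0.3}$, so balls of radius $2T^{0.2}$ carry mass $o(1)$. By \eqref{flux}, balls of radius $T^{0.2}$ carry mass $o(1)$ throughout $[t_T,t_T+T^{0.3}]$. Lemma \ref{l:reg} gives $n\lesssim T^{-0.3}$ on the second half of this interval. The first step with $A=T^{-0.1}$ concludes the proof.

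Suppose instead that $\la<T^{0.3}$ for all large $T$. We shall reach a contradiction. By \eqref{bub} and \eqref{static}, $\|g\|_2\to0$. Hence $n\ge\la^{-2}$ on a set $\Omega\subset B_\la(\xi)$ with $|\Omega|\ge\la^2$. Let $\mathcal B$ be the kernel of $(\alpha-\Delta)^{-1}$. Since $c=\mathcal B*(n-\e\partial_tc)$,
\[
\int a\,\varphi_\ka(n)+C\ka\ge\alpha\la^{-3}\iint_{\Omega\times\Omega}\mathcal B(x-y)\,dx\,dy\gtrsim\min(\la,1/\la).
\]
For $\la\ge1$, the last bound follows by tiling with unit squares and the Cauchy-Schwarz inequality. Now \eqref{static} forces $\la\le T^{-0.3}$, and then $\|g\|_2^2\lesssim T^{-0.6}$. Thus
\begin{equation}\label{tiny}
\int_{|x-\xi|>1}n(t_T)\lesssim T^{-0.6},\qquad\cJ(t_T)\lesssim T^{-0.6}.
\end{equation}

{\sl Third step: the tail is too small.} Let $e(t)=\cE_{1/t}(t)-2M\log t$, whose entropy term is $\int n\log(n+t^{-2})$. By \eqref{dE}, $e'\le-C^{-1}\cD_{1/t}+Ct^{-2}$. At $t=t_T$, \eqref{lowE} and \eqref{tiny} give
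\[
e=\cE_1-\int n\log\frac{n+1}{n+t^{-2}}\ge\cE_1-\pi-2\log t\int_{|x-\xi|>1}n\ge-C .
\]
So $\int_1^\infty\cD_{1/t}\,dt<\infty$, and the rescaled solutions satisfy $\int_{1/4}^1D_1\to0$. By \eqref{tiny}, \eqref{flux} and Lemma \ref{l:outer}, all large times are $\delta_1$-concentrated. Lemma \ref{l:tail} gives $\cJ(t)\gtrsim t^{-1/2}$, which contradicts \eqref{tiny}.
\end{proof}

\section{The critical mass without degradation}\label{s:zero}

Let $\alpha=0$. Then $a=\e\partial_tc$ satisfies
\begin{equation}\label{eqa}
\e\partial_ta-\Delta a=\e\partial_tn .
\end{equation}
The corresponding quantity for a point mass is $\bar a=\e\partial_t\bar c=MG_{t/\e}$, and $\bar a(0,t)=2\e/t$. For a rescaled solution put
\[
J_\xi=\int n\min(|x-\xi|^2,1),\qquad R_{\ka,\xi}=\int\frac{|j|^2}{n+\ka^2}+\|a-\bar a(\cdot-\xi)\|_2^2\ge D_\ka .
\]
We omit $\xi$ when $\xi=0$.

We measure the spread of the density by the unique number $\sigma(t)>0$ such that
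\[
\int\Phi\big(t\,n(x,t)/\sigma(t)^2\big)\,dx=t.
\]
It is continuous and bounded. For the solution rescaled at time $T$,
\begin{equation}\label{sigma}
S_\ka(t)=\ka t\qquad\text{if and only if}\qquad\ka=\sigma(tT)/\sqrt t .
\end{equation}
In view of Theorem \ref{th:reg}, our task is to bound $\sigma$ from below.

\subsection{Total concentration}

A moving point source would dissipate infinite energy. We use this fact in the following form.

\begin{lem}\label{l:drag}
On a time interval, let $\xi\in H^1$ and $p\in L^2$ take values in $\R^2$. If $b\in L^2_{t,x}$ solves $\e\partial_tb-\Delta b=p(t)\cdot\nabla\delta_{\xi(t)}$, then $p=0$.
\end{lem}
\begin{proof}
Testing against $h(t)\psi(x-\xi(t))$ gives $|\nabla\psi(0)\cdot\int hp\,dt|\le C_h\|\psi\|_{H^2}$. But no derivative of $\psi$ at $0$ is controlled by the $H^2(\R^2)$ norm.
\end{proof}

\begin{lem}\label{l:back}
Let $T_m\to\infty$ and $\sigma(T_m)\to0$. Along a subsequence and after translations, the rescaled solutions satisfy $J(t)\to0$ and $\sigma(tT_m)\to0$, locally uniformly on $(0,1]$.
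\end{lem}
\begin{proof}
By Proposition \ref{p:diss}, $\int_{t_0}^1\cD_1$ is bounded for each $t_0>0$. By \eqref{flux}, for $\phi\in C_c^1$ the maps $t\mapsto\int n\phi(\cdot-x)$ are locally equicontinuous, uniformly in $x$. In any compact subinterval of $(0,1)$, choose $t_m$ with $\cD_1(t_m)\le\ka^2$, where $\ka\ge1$ is a constant. Apply Lemma \ref{l:bubble} at $t_m$. We claim that $\la\to0$.

If not, $\|n(t_m)\|_{3/2}$ is bounded along a subsequence. By equicontinuity and Lemma \ref{l:reg}, $n$ and $\nabla c$ are then bounded on $[t_m+\tau/2,t_m+\tau]$, for a fixed small $\tau>0$. Let $N$ be large. If $\|n(t_m+3\tau/4)\|_\infty\le k_0:=M/(2N)$, then $A_{k_0}\ge N$ at that time. Otherwise, Harnack's inequality gives $k_1>0$, independent of $m$, such that $n(t_m+\tau)\ge k_1$ on a ball of area $2N$; then $A_{k_1}\ge N$. In both cases Lemma \ref{l:area} gives $A_k(1)\ge1$ with $k=\min(k_0,k_1)$. Since $\Phi(s)\ge s/(1+s)$, this implies $\sigma(T_m)^2\ge k$, a contradiction.

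So $\la\to0$, and $\|g\|_2\to0$ by \eqref{bub} and \eqref{static}. The subinterval was arbitrary. Hence equicontinuity gives, after translations and extraction, $n(t)\rightharpoonup M\delta_{\xi(t)}$ locally uniformly on $(0,1]$, with $\xi(1)=0$. By \eqref{flux}, $\xi\in H^1_{loc}$. Pass to the weak limit in \eqref{eqa}. Lemma \ref{l:drag} gives $\xi'=0$, so $J\to0$. Finally, $S_\ka\lesssim\rho+J/(\rho^2\ka)$ for all $\rho\le1$, which gives $\sigma(tT_m)\to0$.
\end{proof}

\subsection{The relative free energy}

Let $E_2=-\frac1{2\pi}\log|x|$, $W=E_2*\bar a$ and $V=W(0,t)-W$. Then $0\le V\le\e|x|^2/(2t)$, and $V=4\log|x|+O(1)$ at infinity. Set
\[
P_\la=E_2*(U_\la-\bar a)=\bar c-2\log(1+\la^2/|x|^2),\qquad w=c-P_\la\in H^1,
\]
and
\begin{equation}\label{Q}
\cQ_\ka=\int n\log\frac{n+\ka^2}{U_\la e^V}-\int(n-U_\la)w+\frac12\|\nabla w\|_2^2 .
\end{equation}
With $\la=1$, Onofri's inequality on $\R^2$ (\cite{On}, \cite[Lemma 3.1]{CC}) reads
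\begin{equation}\label{onofri}
M\log\Big(\frac1M\int e^wU_1\Big)\le\int U_1w+\frac12\|\nabla w\|_2^2 .
\end{equation}

\begin{lem}\label{l:Q}
$\cQ_\ka$ does not depend on $\la$, and
\begin{equation}\label{dQ}
\cQ_\ka'\le-\int\frac{|j|^2}{n+\ka^2}-\frac1\e\|a-\bar a\|_2^2+\frac2t\int n\big(1-e^{-\e|x|^2/4t}\big)+M\ka^2+\sqrt M\ka\|a-\bar a\|_2 .
\end{equation}
\end{lem}
\begin{proof}
Expanding $c=P_\la+w$ gives
\[
\frac12\|\nabla c\|_2^2-\int(n-\bar a)c=\frac12\|\nabla w\|_2^2-\int(n-U_\la)w-\int nP_\la+\frac12\int U_\la\,E_2*U_\la-\frac12\int\bar aW .
\]
We have $P_\la=\log(U_\la e^V)-\log(8\la^2)-W(0,t)$ and $\frac12\int U_\la\,E_2*U_\la=-M-2M\log\la$. Also $W(x,t)=W(x/\sqrt t,1)-2\log t$. Therefore
\[
\cQ_\ka=\cE_\ka+M\log\ka^2+\int\bar ac+M\log t+\text{const},
\]
with a constant independent of $\la$. Since $\e\partial_t\bar a=\Delta\bar a$, we have $\e\frac d{dt}\int\bar ac=\int\bar a(2a-n)$. Now \eqref{dQ} follows from \eqref{dE}, $\|\bar a\|_2^2=M\e/t$ and $a_-\le|a-\bar a|$.
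\end{proof}

\subsection{The growth of the aggregate}

For $T\ge1$, let $Y(T)$ be the infimum of those $\ka>0$ for which, for some $\xi$, the solution rescaled at time $T$ satisfies
\[
\sup_{[1/2,1]}J_\xi+\int_{1/2}^1R_{\ka,\xi}\,dt\le\ka^2 .
\]
Then $\cJ\le Y^2$, and $Y$ is bounded by Proposition \ref{p:diss}. With $\beta$ from Lemma \ref{l:tail}, fix $\gamma$ such that $\frac12\max(\beta,1)<\gamma<1$. Define the bounded function
\[
Z(T)=T^{-\gamma}\max\Big\{1,\ \sup_{1\le s\le T}s^\gamma\big(\sigma(s)+Y(s)\big)\Big\}.
\]
It measures the distance to a point mass, with a fading memory of the past. The next proposition says that $Y$ is negligible on this scale, while $\sigma$ grows at least like $t^{\e-1/2}$.

\begin{proposition}\label{p:key}
For each $\delta>0$ there is $\sigma_0\in(0,\frac12)$ such that, if $T\ge1/\sigma_0$ and $\sigma(T)\le\sigma_0$, then $T$ is $\delta_1$-concentrated and
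\[
Y(s)\le\delta Z(T),\qquad\sigma(s)\le(s/T)^{\e-1/2}\sigma(T)+\delta Z(T)\qquad\text{for }T/2\le s\le T .
\]
\end{proposition}
\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence $T=T_m\to\infty$ with $\sigma(T_m)\to0$. Lemmas \ref{l:back} and \ref{l:outer} give the concentration. We consider the rescaled solutions, write $Z=Z(T_m)$, and assume that $Z\to Z_\infty\ge0$. Let $\ka=\eta Z$ with $\eta\in(0,1]$ fixed. Unless stated otherwise, estimates are locally uniform in $t\in(0,1]$ and may depend on $\eta$.

{\sl First step: centring.} We show that, after a translation,
\begin{gather}
J\lesssim Z^2,\qquad S_\ka\lesssim Z,\qquad\int_t^1R_\ka\lesssim Z^2,\label{b1}\\
\int n\min(|x|,1)\le Ct^{-\gamma}Z\quad\text{with one constant for all }t\in(0,1].\label{b2}
\end{gather}
The bound on $S_\ka$ follows from \eqref{sigma} and the concavity of $\Phi$. If $Z_\infty>0$, we use the translation of Lemma \ref{l:back}, and the other bounds follow from Proposition \ref{p:diss}.

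Let $Z_\infty=0$. Consider the times $s=2^{-i}$ for which $s^{-\gamma}Z$ is less than a small constant; they satisfy $sT\ge1$. Since $Y(sT)\le s^{-\gamma}Z$, there are points $\xi_i$ such that
\[
\sup_{[s/2,s]}\int n\min(|x-\xi_i|^2/s,1)+\int_{s/2}^sR_{\ka_i,\xi_i}\le4s^{-2\gamma}Z^2,\qquad\ka_i=2s^{-\gamma-1/2}Z .
\]
Comparing at time $s/2$ gives $|\xi_i-\xi_{i+1}|\le Cs^{1/2-\gamma}Z$. Translate so that $\xi_0=0$. As $\gamma>\frac12$, we get $|\xi_i|\le Cs^{1/2-\gamma}Z$. This yields \eqref{b1}, and \eqref{b2} on these intervals. For smaller times \eqref{b2} is trivial. Both bounds survive translations of size $O(Z)$.

{\sl Second step: $J=o(Z^2)$.} Since $J\to0$, the bubble of Lemma \ref{l:bubble} satisfies $\la\to0$. Integrating \eqref{S1} in time, and integrating $\sqrt{U_{\la,\xi}}=\sqrt n-g$ over $B_1(\xi)$, we obtain
\begin{equation}\label{b3}
\int_t^1\Gamma_\ka\lesssim Z,\qquad\la\log(1/\la)\lesssim Z+\sqrt{\la\Gamma_\ka}.
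\end{equation}
So every interval contains \emph{good times}, at which $\Gamma_\ka+\|a-\bar a\|_2\lesssim Z$. At good times, \eqref{b3} and \eqref{bub} give
\begin{equation}\label{good}
\la=o(Z),\qquad\|g\|_2^2\lesssim\la Z,\qquad J_\xi\lesssim\la^2\log(1/\la)+\|g\|_2^2=o(Z^2).
\end{equation}

If $Z_\infty>0$, we already know that $J=o(Z^2)$. Let $Z_\infty=0$, and set $\zeta_m=(MZ)^{-1}\int n\,x\chi$, where $\chi$ is a cut-off equal to $1$ on $B_1$. By \eqref{flux} and \eqref{b1}, $\zeta_m$ is bounded in $H^1_{loc}$. So we may assume that $\zeta_m\to\zeta$ locally uniformly. Taylor's formula and $J\lesssim Z^2$ give $(n-M\delta_0)/Z\to-M\zeta\cdot\nabla\delta_0$. By \eqref{eqa}, a weak $L^2$ limit $b$ of $(a-\bar a)/Z$ solves
\[
\e\partial_tb-\Delta b=-\e M\zeta'\cdot\nabla\delta_0.
\]
By Lemma \ref{l:drag}, $\zeta$ is constant. After a translation by $Z\zeta$, we have $\zeta=0$. At good times this gives $\xi=o(Z)$, hence $J=o(Z^2)$. Finally, apply \eqref{flux} to a smooth weight that is comparable to $\min(|x|^2,1)$ and constant outside $B_2$. The resulting moment has derivative $O(Z\sqrt{R_\ka})$, so its quotient by $Z^2$ is equicontinuous. Thus $J=o(Z^2)$ at all times.

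{\sl Third step: low frequencies.} In Fourier variables,
\[
(\hat c-\hat{\bar c})(k,t)=e^{-|k|^2t/\e}\,\widehat{c_0^T}(k)+\frac1\e\int_0^te^{-|k|^2(t-s)/\e}(\hat n(k,s)-M)\,ds .
\]
Here $|\widehat{c_0^T}|\le\|c_0\|_1/T=o(Z)$, because $\gamma<1$. Also $|\hat n-M|\le(2+|k|)\int n\min(|x|,1)$. By the second step, \eqref{b2} and dominated convergence,
\begin{equation}\label{lowf}
\sup_{|k|\le K}|\hat c-\hat{\bar c}|=o(Z)\qquad\text{for every }K .
\end{equation}

{\sl Fourth step: the energy at a good time.} Choose a good time $t_1\in[\frac18,\frac14]$. By a translation of size $o(Z)$, which preserves the previous steps, we centre its bubble at $0$. We prove that
\begin{equation}\label{upQ}
\cQ_\ka(t_1)\le\pi\ka^2+o(Z^2).
\end{equation}
Use \eqref{Q} with the $\la$ of this bubble. Since $-\Delta w=n-U_\la-(a-\bar a)$, the last two terms of \eqref{Q} equal
\[
-\tfrac12\|\nabla w\|_2^2-\int(a-\bar a)w\le\frac{\|a-\bar a\|_2^2}{2K^2}+C\|a-\bar a\|_2\,\|\hat w\|_{L^2(|k|\le K)}.
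\]
We have $\|P_\la-\bar c\|_2\lesssim\la=o(Z)$. By \eqref{lowf}, the right hand side is at most $CZ^2/K^2+o(Z^2)$, and $K$ is arbitrary.

The first term of \eqref{Q} is the integral of $n\log\frac{n+\ka^2}{U_\la e^V}-n+U_\la$. Note that $U_\la e^V\ge U_\la$ and $U_\la e^V\gtrsim\la^2$. Let $\Omega=\{n>16U_\la\}$. We bound the integrand in three regions.
\begin{itemize}
\item On $\Omega$ it is at most $n\log(CZ^2/\la^2)+n^{3/2}/Z$, and $n\lesssim g^2$. By \eqref{bub} and \eqref{good}, the integral is at most $C\la Z\log(Z/\la)=o(Z^2)$.
\item On $B_1\setminus\Omega$ it is at most $\ka^2+n\log(n/U_\la)-n+U_\la\le\ka^2+Cg^2$.
\item Outside $B_1\cup\Omega$ it is at most $CU_\la\log(Z/\la)$. The integral is at most $C\la^2\log(Z/\la)=o(Z^2)$.
\end{itemize}
This proves \eqref{upQ}.

{\sl Fifth step: the energy at the final time.} We prove that $\cQ_\ka(1)\ge-o(Z^2)$. Use \eqref{Q} with $\la=1$. Put $\mu=\int_{|x|>1}n\le J$ and $B=\log(\frac1M\int e^wU_1)$. Jensen's inequality gives
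\[
\int_{B_1}n\big(\log(n/U_1)-w\big)\ge-\mu-(M-\mu)B,
\]
and $\int_{B_1}nV\lesssim J$. Outside $B_1$, the function $U_1e^V$ is bounded, and $w\le C$ by Lemma \ref{l:outer}. With \eqref{onofri} we obtain
\[
\cQ_\ka(1)\ge-CJ+\mu(B+\log\ka^2).
\]
It remains to see that $e^B\gtrsim Z^{-2}$. We have $e^B\gtrsim\int_{B_1}e^c$, so this is clear if $Z_\infty>0$. If $Z_\infty=0$, then for $|x|\le Z$ and $Z^2\le s\le\frac12$,
\[
\big(G_{s/\e}*n(1-s)\big)(x)\ge\frac\e{4\pi s}\big(M-CZ^2/s\big).
\]
By \eqref{duh}, $c\ge4\log(1/Z)-C$ on $B_Z$. Thus $\int_{B_1}e^c\gtrsim Z^{-2}$, as required.

Integrating \eqref{dQ} over $[t_1,1]$ now gives
\[
\int_{1/4}^1R_\ka\le C\eta^2Z^2+o(Z^2),
\]
with $C$ independent of $\eta$. As $\eta$ is arbitrary, $Y(tT)=o(Z)$ on $[\frac12,1]$, and $\int_{1/4}^1\|a-\bar a\|_2^2=o(Z^2)$.

{\sl Sixth step: growth.} Let $S=\int_{B_1}\sqrt n$. Whenever $\ka$ is comparable to $Z$,
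\begin{equation}\label{SS}
S_\ka=S+o(Z),\qquad\int\bar a\,\varphi_\ka(n)=\frac{2\e}tS+o(Z).
\end{equation}
Indeed, on $B_\rho$ the functions $\ka\Phi(n/\ka^2)$ and $\varphi_\ka(n)$ equal $\sqrt n+O(\ka)$, and $\bar a=2\e/t+O(\rho^2)$. So $B_\rho$ contributes an error $O(\rho^2Z)$. Its complement contributes $O(J/(\rho^2\ka)+\sqrt J/\rho)=o(Z)$, and $\rho$ is arbitrary.

By \eqref{S1} and \eqref{SS},
\[
(t^{-\e}S_\ka)'\ge-C\ka-C\|a-\bar a\|_2-o(Z)\quad\text{on }[\tfrac12,1],
\]
with $C$ independent of $\eta$. Hence $S(t)\le t^\e S(1)+o(Z)$. Finally, $\sigma(tT)=S(t)/\sqrt t+o(Z)$. This follows from \eqref{sigma} and \eqref{SS} if $\sigma(tT)\ge\eta Z$. Otherwise both $\sigma(tT)$ and $S(t)/\sqrt t$ are at most $\eta Z+o(Z)$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:main} for $M=8\pi$, $\alpha=0$}\label{ss:end}

Fix $\theta\in[0,\frac12)$ with $\theta>\frac12-\e$. Take $\delta$ small and $\sigma_0$ as in Proposition \ref{p:key}, and set $T_*=1/\sigma_0$. Call a time $s$ \emph{balanced} if $Z(s)\le2\sigma(s)$.

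{\sl First step: balance persists.} Let $s\ge T_*$ and $\sigma(s)\le\sigma_0$. Since $\gamma+\e>\frac12$, Proposition \ref{p:key} gives $Z(s)\le\max\{2^{-\gamma}Z(s/2),\ \sigma(s)+2\delta Z(s)\}$. Hence
\begin{equation}\label{rec}
Z(s)\le\max\{2^{-\gamma}Z(s/2),\ 2\sigma(s)\}.
\end{equation}
Suppose that $s/2$ is balanced. Then
\[
\sigma(s/2)\le2^{1/2-\e}\sigma(s)+2\delta\big(\sigma(s/2)+\sigma(s)\big).
\]
For small $\delta$ this gives $\sigma(s)\ge2^{-\theta}\sigma(s/2)$. Since $\theta<\gamma$, \eqref{rec} shows that $s$ is balanced too.

{\sl Second step: balance is reached.} Let $T\ge T_*$ with $\sigma(T)\le\sigma_0$. Let $T_0\ge T_*$ be the smallest time such that $\sigma\le\sigma_0$ on $[T_0,T]$. Either $T_0=T_*$ or $\sigma(T_0)=\sigma_0$, so $\sigma(T_0)\gtrsim1$. By Lemma \ref{l:back}, for every $N$ there is $\sigma_N>0$, independent of $T$, such that $\sigma\ge\sigma_N$ on $[T_0,NT_0]$.

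By Proposition \ref{p:diss} and Theorem \ref{th:reg}, $n\lesssim1/T_0$ on $[\frac32T_0,2T_0]$. Suppose that $T\ge2T_0$. Then $2T_0$ is $\delta_1$-concentrated. Lemma \ref{l:reg} and Harnack's inequality give $m_0\gtrsim1$ in Lemma \ref{l:tail}, started at $2T_0$. Therefore
\[
Z(s)\ge\sqrt{\cJ(s)}\gtrsim(s/T_0)^{-\beta/2}\qquad\text{on }[2T_0,T].
\]
Consider the times $s=2^{-i}T$ in $[2T_0,T]$, in increasing order. As long as none of them is balanced, \eqref{rec} gives $Z(s)\lesssim(s/T_0)^{-\gamma}$. Since $\gamma>\beta/2$, there is $N$ independent of $T$ such that, if $T\ge NT_0$, one of these times is balanced and at most $NT_0$. By the first step,
\begin{equation}\label{alt}
\text{either}\quad\sigma(T)\ge\sigma_N,\qquad\text{or}\quad T\text{ is balanced and }\sigma(T)\ge\sigma_NT^{-\theta}.
\end{equation}

{\sl Third step: pointwise bounds.} If $\e>\frac12$, take $\theta=0$. Then $\sigma\gtrsim1$ on $[1,\infty)$. Proposition \ref{p:diss} and Theorem \ref{th:reg} give $\|n(t)\|_\infty\lesssim1/t$.

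Let $\e\le\frac12$, and put $\sigma_*=\min(\sigma_0,\sigma_N/2)$. Suppose that $T\ge T_*$ and $\ka:=\sigma(T)\le\sigma_*$. By \eqref{alt}, $T$ is balanced. So the rescaled solution satisfies $S_\ka(1)=\ka$ and $\int_{1/2}^1D_\ka\le4\delta^2\ka^2$. Let $[1-\tau,1]\subset[\frac12,1]$ be the largest interval on which $S_\ka\ge\ka/2$. On it, \eqref{S2} and Theorem \ref{th:reg}(i) with $K=2$ give
\[
|S_\ka'|\lesssim\sqrt{LD_\ka}+D_\ka/\ka,\qquad L=1+\log(1/\ka).
\]
If $\tau<\frac12$, it follows that $1\lesssim\delta\sqrt{L\tau}+\delta^2$. So $\tau\gtrsim1/L$ for small $\delta$. Theorem \ref{th:reg}(ii) and \eqref{alt} now give
\begin{equation}\label{final}
T\|n(T)\|_\infty\le\ka^{-2}e^{C\sqrt L}\lesssim T^{2\theta}e^{C\sqrt{\log T}}.
\end{equation}

Suppose finally that $T$ is large and $\sigma(T)>\sigma_*$. Either $\sigma>\sigma_*$ on $[\frac34T,T]$, or the preceding lower bound on $\tau$ applies at the last time in this interval when $\sigma=\sigma_*$. In both cases the rescaled solution satisfies $S_{\sigma_*}\gtrsim1$ on an interval of fixed length ending at $1$. Theorem \ref{th:reg} gives $T\|n(T)\|_\infty\lesssim1$.

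So \eqref{final} bounds $T\|n(T)\|_\infty$ by $CT^{2\theta}e^{C\sqrt{\log T}}$ for all large $T$. Since $\theta$ can be taken arbitrarily close to $\frac12-\e$, the proof is complete.\qed

\section{Concentration}\label{s:sharp}

We prove Theorem \ref{th:sharp}. The second moment $I(t)=\int|x|^2n$ stays finite, because $\|\nabla c\|_\infty$ is locally integrable in time. Hence $n\log n\in L^1$ for $t>0$, and $\cQ_0=\lim_{\ka\to0}\cQ_\ka$ is finite.

{\sl First step: a Lyapunov functional.} Let
\[
\mathcal L=\cQ_0+\frac I{2t},\qquad u=\frac{\e|x|^2}{4t}.
\]
By Jensen's inequality and \eqref{onofri}, $\cQ_0\ge-\int nV\ge-\e I/(2t)$. So $\mathcal L\ge I/(4t)$. Integrate \eqref{dQ} in time and let $\ka\to0$. We obtain, in the integrated sense,
\[
\cQ_0'\le-\int\frac{|j|^2}n+\frac2t\int n(1-e^{-u}).
\]
Since $I'=-2\int x\cdot j$, Young's inequality gives
\[
\Big(\frac I{2t}\Big)'\le\int\frac{|j|^2}n-\frac I{4t^2}=\int\frac{|j|^2}n-\frac1{\e t}\int nu .
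\]
For $\e\le\frac12$ we conclude that
\[
\mathcal L'\le-\frac2t\int n\,(u-1+e^{-u})\le0 .
\]
Thus $I\lesssim t$ for $t\ge1$, and the right hand side is integrable on $[1,\infty)$. So the rescaled solutions satisfy $\int_{1/2}^1J\,dt\to0$. By \eqref{flux} and Proposition \ref{p:diss}, $J(1)\to0$. This is the first assertion of the theorem. It also gives $\sigma(T)\to0$.

{\sl Second step: radial solutions.} Let $m(x)=\int_{|y|>|x|}n(y)\,dy$, so that $\int m=\pi I$. On the circle of radius $r$ we have $2\pi x\cdot\nabla c=\int_{B_r}(a-n)$. Hence, for every $\xi$,
\begin{equation}\label{virial}
I'=4M-\frac{M^2}{2\pi}+\frac1\pi\int am\le\frac{2\e}tI+\frac1\pi\|m\|_2\,\|a-\bar a(\cdot-\xi)\|_2 .
\end{equation}
Rescale at a large time $T$. Put $Z=Z(T)$, $L=\log(1/Z)$ and $\bar I=\sup_{[1/2,1]}I$. By \eqref{alt}, $T$ is balanced, so $Z\le2\sigma(T)\to0$. The Cauchy-Schwarz inequality with weight $|x|^2+Z^4$ gives
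\[
Z\lesssim S_{\sigma(T)}(1)\lesssim\int_{B_1}\sqrt n+\frac{\bar I}Z\lesssim\sqrt{L(\bar I+Z^4)}+\frac{\bar I}Z .
\]
Therefore $Z^2\lesssim L\bar I$, and in particular $Z^2\lesssim\sqrt{\bar I}$.

Apply Lemma \ref{l:bubble} with $\ka=Z$ on $[\frac12,1]$. By \eqref{b1}, half of the mass lies in a ball of radius $CZ$, so $\la\lesssim Z$. Then \eqref{b3} and \eqref{bub} give
\[
\int_{1/2}^1\la^2\,dt\lesssim Z^2/L^2,\qquad\int_{1/2}^1\|g\|_2^2\,dt\lesssim Z^2 .
\]
We may centre the bubble at $0$. Indeed, $n$ is radial, so
\[
\big\|\sqrt{U_{\la,\xi}}-\sqrt{U_\la}\big\|_2\le\big\|\sqrt{U_{\la,\xi}}-\sqrt{U_{\la,-\xi}}\big\|_2\le2\|g\|_2.
\]
Consequently
\[
m\lesssim\frac{\la^2}{\la^2+|x|^2}+\min\Big(\|g\|_2^2,\frac I{|x|^2}\Big),\qquad\|m\|_2\lesssim\la+\|g\|_2\sqrt I .
\]
By Proposition \ref{p:key}, $Y(T)=o(Z)$. For a suitable $\xi$, the time integral of the last term in \eqref{virial} is therefore
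\[
o(Z)\,\big(Z/L+Z\sqrt{\bar I}\,\big)=o(\bar I).
\]
In the original variables, this gives $I(T)\le(2^{2\e}+o(1))\,I(T/2)$. Hence $I(t)\le t^{2\e+o(1)}$. Half of the mass lies in a ball of radius $C\sqrt I$, so $\|n(t)\|_\infty\gtrsim1/I(t)\ge t^{-2\e-o(1)}$. Together with Theorem \ref{th:main}(ii), this proves Theorem \ref{th:sharp}.\qed

\section{Appendix: proof of Lemma \ref{l:gns}}

Following \cite{CF}, we lift the inequality to $\R^4$ and use the theorem of Bianchi and Egnell \cite{BE}. Let $\mathcal M$ be the set of functions $A/(\ell^2+|z-z_0|^2)$ on $\R^4$, with $A\in\R$, $\ell>0$ and $z_0\in\R^4$. They are the extremals of the Sobolev inequality $\|\nabla F\|_2^2\ge\mathsf S\|F\|_4^2$. The theorem states that, for all $F\in\dot H^1(\R^4)$,
\[
\inf_{F_*\in\mathcal M}\|\nabla(F-F_*)\|_2^2\lesssim\|\nabla F\|_2^2-\mathsf S\|F\|_4^2 .
\]

By scaling, assume $\la=1$. For $(x,y)\in\R^2\times\R^2$ let $F=f(x)^2/(1+f(x)^2|y|^2/\sqrt8)$. Integration in $y$ gives
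\[
\int F^4dy=\frac{\sqrt8\pi}3f^6,\qquad\int|\nabla_xF|^2dy=\frac{4\sqrt8\pi}3|\nabla f|^2,\qquad\int|\nabla_yF|^2dy=\frac{2\pi}3f^4 .
\]
The choice $f=U_1^{1/4}$ has $\Gamma=0$ and gives an element of $\mathcal M$ with the same $L^4$ norm as $F$. Hence
\[
\|\nabla F\|_2^2-\mathsf S\|F\|_4^2=\frac{\sqrt8\pi}6\Gamma-\frac{2\pi}3\Big(8\pi-\int f^4\Big).
\]
It follows that $0\le8\pi-\int f^4\lesssim\Gamma$. The remaining estimates are trivial unless $\Gamma$ is small, which we now assume.

Choose $F_*\in\mathcal M$ with $\|\nabla(F-F_*)\|_2+\|F-F_*\|_4\lesssim\sqrt\Gamma$. Let $\xi$ be the $x$-component of its centre, and $\rho=\ell^2+|x-\xi|^2$. For fixed $x$, apply the triangle inequality in $y$ to $\|\nabla_y\cdot\|_2$ and to $\|\cdot\|_4$. This gives
\[
\big\|f^2-|A|\rho^{-1}\big\|_2+\big\|f^{3/2}-8^{-1/8}|A|\rho^{-3/4}\big\|_4\lesssim\sqrt\Gamma .
\]
Comparing $L^2$ norms in the first term, we find $|A|/\ell=\sqrt8+O(\sqrt\Gamma)$. Therefore
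\[
\big\|f^2-U_{\ell,\xi}^{1/2}\big\|_2+\big\|f^{3/2}-\ell^{1/4}U_{\ell,\xi}^{3/8}\big\|_4\lesssim\sqrt\Gamma .
\]
By Chebyshev's inequality, there is a point of $B_\ell(\xi)$ at which both approximations hold with relative error $O(\sqrt\Gamma)$. This forces $\ell=1+O(\sqrt\Gamma)$. We may thus replace $\ell$ by $1$, and the lemma follows.\qed

\begin{thebibliography}{99}
\bibitem{AS} D.~G. Aronson and J. Serrin, Local behavior of solutions of quasilinear parabolic equations, Arch. Rational Mech. Anal. 25 (1967), 81--122.
\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991), 18--24.
\bibitem{BCD} P. Biler, L. Corrias and J. Dolbeault, Large mass self-similar solutions of the parabolic-parabolic Keller-Segel model of chemotaxis, J. Math. Biol. 63 (2011), 1--32.
\bibitem{BCC} A. Blanchet, E.~A. Carlen and J.~A. Carrillo, Functional inequalities, thick tails and asymptotics for the critical mass Patlak-Keller-Segel model, J. Funct. Anal. 262 (2012), 2142--2230.
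\bibitem{BCM} A. Blanchet, J.~A. Carrillo and N. Masmoudi, Infinite time aggregation for the critical Patlak-Keller-Segel model in $\R^2$, Comm. Pure Appl. Math. 61 (2008), 1449--1481.
\bibitem{BDP} A. Blanchet, J. Dolbeault and B. Perthame, Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions, Electron. J. Differential Equations 2006, No. 44.
\bibitem{BC} F. Buseghin and C. Collot, Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass, arXiv:2606.20866.
\bibitem{CC} V. Calvez and L. Corrias, The parabolic-parabolic Keller-Segel model in $\R^2$, Commun. Math. Sci. 6 (2008), 417--447.
\bibitem{CF} E.~A. Carlen and A. Figalli, Stability for a GNS inequality and the log-HLS inequality, with application to the critical mass Keller-Segel equation, Duke Math. J. 162 (2013), 579--625.
\bibitem{CEM} L. Corrias, M. Escobedo and J. Matos, Existence, uniqueness and asymptotic behavior of the solutions to the fully parabolic Keller-Segel system in the plane, J. Differential Equations 257 (2014), 1840--1878.
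\bibitem{Ho1} T. Hosono, Global existence for the fully parabolic Keller-Segel system with critical mass on the plane, arXiv:2602.03768.
\bibitem{Ho2} T. Hosono, Boundedness of radial solutions to the parabolic-parabolic Keller-Segel system on the plane with subcritical mass, arXiv:2610.28230.
\bibitem{KS} E.~F. Keller and L.~A. Segel, Initiation of slime mold aggregation viewed as an instability, J. Theor. Biol. 26 (1970), 399--415.
\bibitem{Mi13} N. Mizoguchi, Global existence for the Cauchy problem of the parabolic-parabolic Keller-Segel system on the plane, Calc. Var. Partial Differential Equations 48 (2013), 491--505.
\bibitem{Mi20} N. Mizoguchi, Finite-time blowup in Cauchy problem of parabolic-parabolic chemotaxis system, J. Math. Pures Appl. 136 (2020), 203--238.
\bibitem{Mo} J. Moser, A sharp form of an inequality by N. Trudinger, Indiana Univ. Math. J. 20 (1971), 1077--1092.
\bibitem{Na} T. Nagai, Global existence and decay estimates of solutions to a parabolic-elliptic system of drift-diffusion type in $\R^2$, Differential Integral Equations 24 (2011), 29--68.
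\bibitem{NSY} T. Nagai, Y. Seki and T. Yamada, Boundedness of solutions to a parabolic attraction-repulsion chemotaxis system in $\R^2$: the attractive dominant case, Appl. Math. Lett. 121 (2021).
\bibitem{NSU} T. Nagai, R. Syukuinn and M. Umesako, Decay properties and asymptotic profiles of bounded solutions to a parabolic system of chemotaxis in $\R^n$, Funkcial. Ekvac. 46 (2003), 383--407.
\bibitem{On} E. Onofri, On the positivity of the effective action in a theory of random surfaces, Comm. Math. Phys. 86 (1982), 321--326.
\bibitem{Pa} C.~S. Patlak, Random walk with persistence and external bias, Bull. Math. Biophys. 15 (1953), 311--338.
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: parabolic equations, Indiana Univ. Math. J. 56 (2007), 879--908.
\bibitem{Wei} D. Wei, Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation, J. Funct. Anal. 274 (2018), 388--401.
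\end{thebibliography}
\end{document}
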